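\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}

\newtheorem{cor}{Corollary}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{Def}{Definition}[section]

\newcommand{\R}{\mathbb{R}}
\newcommand{\vol}{{\rm vol}}
\newcommand{\Vs}{{\rm Vol}_s}
\newcommand{\Int}{{\rm Int}}
\newcommand{\qed}{\hspace*{\fill}Q.E.D.}

\title{\bf Manifolds with Nonnegative Scalar Curvature at Infinity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that a complete manifold of dimension between three and seven, with
nonnegative scalar curvature outside a compact set, is exhausted by domains whose
boundaries have almost nonnegative Yamabe invariant. It follows that $\R^3$ is the
only contractible $3$-manifold with a complete metric of nonnegative scalar
curvature, and that there is no such metric on an open handlebody of genus at
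least two, or on the interior of a compact $4$-manifold with hyperbolic boundary.
\end{abstract}

\section{Introduction}

The sign of the scalar curvature restricts the topology of a manifold. On a closed
manifold, a positive scalar curvature is automatically bounded away from zero. On
an open manifold it can decay arbitrarily fast, and then much less is known. Yau
asked for a classification of the $3$-manifolds that carry complete metrics of
positive scalar curvature \cite[Problem 27]{Yau}. Two test cases are whether a
contractible one must be $\R^3$ \cite{Wang}, and Gromov's question of whether an
open handlebody of genus at least two can occur \cite{Gromov4}. We settle both by
means of a general result about ends.

Throughout the paper, $(M,g)$ is a complete connected noncompact Riemannian
manifold of dimension $n$, with scalar curvature $R$. We put $m=n-1$. A
{\em domain} is a compact smooth submanifold of codimension zero.

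\begin{Def}
$M$ has nonnegative scalar curvature at infinity if $R\ge 0$ on the complement of
some compact set.
\end{Def}

There are strong topological results when $R$ has a positive lower bound
\cite{GL83,CWY,CMM}, or a lower bound $C/d(x_0,\cdot)^2$ with $C$ large enough
\cite{BGS,Chen,WZ}. With no such bound, Wang excluded a class of contractible
$3$-manifolds that includes the Whitehead manifold \cite{Wang}. Chodosh, Lai and
Xu answered the two questions above for metrics of bounded geometry, using inverse
mean curvature flow \cite{CLX}. We will assume nothing about the sectional
curvature, the injectivity radius or the volume growth.

\begin{Def}
If $X$ is a closed manifold then $\Vs(X)$ is the infimum of the volumes of the
Riemannian metrics on $X$ with scalar curvature at least $-1$.
\end{Def}

This invariant is additive over connected components. For a connected surface, the
Gauss-Bonnet formula and uniformization give
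\begin{equation} \label{surface}
\Vs(X) \: = \: 4\pi \max(0,-\chi(X)).
\end{equation}
In higher dimensions, $\Vs$ measures the negative part of the Yamabe invariant.

\begin{prop} \label{prop1}
Suppose that $3\le n\le 7$ and that $M$ has nonnegative scalar curvature at
infinity. Given a compact set $K\subset M$ and $\delta>0$, there is a connected
domain $\Omega$ with $K\subset \Int(\Omega)$ and
\begin{equation}
\Vs(\partial\Omega) \: < \: \delta .
\end{equation}
\end{prop}

From now on, all manifolds are oriented. By (\ref{surface}), when $n=3$ the
proposition gives an exhaustion of $M$ by domains bounded by spheres and tori.

To obtain topological conclusions in other dimensions, we compare $\Vs$ with the
simplicial volume $\|\cdot\|$ of \cite{Gromov82}. Gromov conjectured
\cite{Gromov86} that there is a constant $C_m$ such that
\begin{equation} \label{gromov}
\|X\| \: \le \: C_m \, \Vs(X)
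\end{equation}
for all closed $m$-manifolds $X$. For $m=2$ this follows from (\ref{surface}). For
$m=3$ it is a consequence of Perelman's work; see \cite[Section 2]{AST}. A proof
in all dimensions has been announced in the preprint \cite{OpenAI}. When $m\ge 4$
we keep (\ref{gromov}) as a hypothesis.

\begin{Def}
Let $X$ be a closed connected $m$-manifold. We say that $M$ has a tame end with
cross-section $X$ if there is a proper smooth embedding
$[0,\infty)\times X\rightarrow M$.
\end{Def}

\begin{prop} \label{prop2}
Suppose that $n\in\{3,4\}$, or that $n\in\{5,6,7\}$ and (\ref{gromov}) holds in
dimension $m$. If $M$ has nonnegative scalar curvature at infinity and a tame end
with cross-section $X$, then $\|X\|=0$. Equivalently, $\int_X\omega=0$ for every
bounded class $\omega\in {\rm H}^m(X;\R)$.
\end{prop}

\noindent
\textbf{Example :} If a compact $4$-manifold has hyperbolic boundary then its
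interior has no complete metric of nonnegative scalar curvature. This applies even
when the manifold is contractible. For nonnegative Ricci curvature, obstructions
of this kind were found in \cite[Proposition 6.1]{CMS}.\\

Proposition \ref{prop1} is also useful for ends that are not tame. Together with
Wang's theorem, it yields the following.

\begin{prop} \label{prop3}
A complete contractible $3$-manifold with nonnegative scalar curvature is
diffeomorphic to $\R^3$.
\end{prop}

Here are the consequences for interiors of compact manifolds of low dimension.
Part 1 answers Gromov's question, and part 2 solves Yau's problem within this
class.

\begin{cor} \label{cor1}
Let $N$ be a compact connected $n$-manifold with nonempty boundary.\\
1. For $n=3$, there is a complete metric on $\Int(N)$ with nonnegative scalar
curvature at infinity exactly when each component of $\partial N$ has genus at
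most one.\\
2. For $n=3$, there is a complete metric on $\Int(N)$ with positive scalar
curvature exactly when $N$ is a connected sum of spherical space forms and copies
of $S^1\times S^2$, $D^3$ and $S^1\times D^2$.\\
3. For $n=4$, if there is a complete metric on $\Int(N)$ with nonnegative scalar
curvature at infinity then each component of $\partial N$ is a connected sum of
graph manifolds.
\end{cor}

We do not obtain the classification for arbitrary open $3$-manifolds, and we do
not determine which graph manifolds occur in part 3.

The strategy comes from Lott and Shen \cite{LS}, who reached the conclusion of
Proposition \ref{prop2} from quadratic curvature decay and slow volume growth.
They rescale a distant annulus so that its curvature is bounded and its volume is
small. They then cut it along a hypersurface with the same two properties, and
evaluate bounded cohomology classes on that hypersurface. We replace their
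constant rescaling by a variable one, $u^{p-1}g$, where $\Delta u=u^p$. For a
suitable $p$, the rescaled manifold has cuts of arbitrarily small volume, whatever
the volume growth of $g$ may be. To control the scalar curvature of a cut, we take
it to be one of Gromov's $\mu$-bubbles \cite{Gromov4}, in the weighted form used
in \cite{CL,Xu}. The existence argument and the second variation formula for these
are standard. What is new is the choice of the weight.

\section{Examples}
\noindent
1. Let $(X,g_X)$ be a closed Riemannian $m$-manifold. The metric
$dt^2+t^{2a}g_X$ on $[1,\infty)\times X$ has scalar curvature
\begin{equation} \label{warped}
R \: = \: t^{-2a}R_X \: + \: ma(2-na)\,t^{-2}.
\end{equation}
This is positive if $R_X\ge 0$ and $a=1/n$. Hence spheres and tori are
cross-sections of ends with positive scalar curvature.\\ \\
2. Take $a=1$ in (\ref{warped}), with any $X$. Then $R\ge -C/t^2$ for some $C$.
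Thus the sign condition in Propositions \ref{prop1} and \ref{prop2} cannot be
replaced by quadratic decay of the negative part of $R$.\\ \\
3. Let $X$ be a compact quotient of the three-dimensional Heisenberg group. On
$[1,\infty)\times X$, the metric
\begin{equation}
dt^2 \: + \: t^{10/11}(dx^2+dy^2) \: + \: t^{-2/11}(dz-x\,dy)^2
\end{equation}
has $R=\left(\frac{6}{11}-\frac12\right)t^{-2}>0$. Since $X$ is enlargeable and
has no flat metric, it has no metric of nonnegative scalar curvature \cite{GL83}.
So the sign condition on an end need not pass to its cross-section.\\ \\
4. Every handlebody embeds in the round $3$-sphere. This shows that completeness
is needed in Corollary \ref{cor1}.

\section{Proof of Proposition \ref{prop1}}

After enlarging $K$, we can assume that it is a nonempty connected domain and that
$R\ge 0$ on $U=M-\Int(K)$. Let $K'$ be the closed $1$-neighborhood of $K$. Put
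\begin{equation}
p \: = \: 1+\frac{9}{2m}.
\end{equation}
Then $1<p\le \frac{13}{4}$. The first two lemmas make no use of the curvature
assumption.

\begin{lem} \label{lem1}
There are a smooth function $u:U\rightarrow(0,1]$ and a constant $F<\infty$ such
that $\Delta u=u^p$, $u=1$ on $\partial K$, and for all $s\in(0,1]$,
\begin{equation} \label{flux}
\vol\{u>s\} \: \le \: F s^{-p}, \qquad
\int_{\{u<s\}}|\nabla u|^2 \: \le \: Fs .
\end{equation}
\end{lem}
{\it Proof}:
Exhaust $M$ by domains $D_j$ with $K\subset\Int(D_j)$. The constants $0$ and $1$
are a subsolution and a supersolution of the problem
\begin{equation}
\Delta u_j=u_j^p \mbox{ on } D_j\cap U, \qquad
u_j=1 \mbox{ on } \partial K, \qquad u_j=0 \mbox{ on } \partial D_j .
\end{equation}
Hence there is a solution with $0\le u_j\le 1$. By the interior and boundary
elliptic estimates, after passing to a subsequence the $u_j$ converge in $C^2$ on
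compact subsets of $U$ to a solution $u$. In particular,
$F=\sup_j\int_{\partial K}|\nabla u_j|$ is finite. Each component of $U$ meets
$\partial K$, so $u>0$ by the strong maximum principle. It follows that $u$ is
smooth.

The outward normal derivative of $u_j$ on $\partial D_j$ is nonpositive.
Integrating the equation therefore gives $\int u_j^p\le F$. Multiplying the
equation by $\min(u_j,s)$ and integrating by parts gives
$\int_{\{u_j<s\}}|\nabla u_j|^2\le Fs$. By Fatou's lemma, both inequalities hold
for $u$, and (\ref{flux}) follows. \qed \\

Put $w=u^{9/4}$ on $U$ and $w=1$ on $K$. This is a positive continuous function on
$M$. Our choice of $p$ means that
\begin{equation} \label{scale}
u^{p-1} \: = \: w^{2/m}.
\end{equation}
Thus the integral of $w$ over a hypersurface in $U$ is its volume in the rescaled
metric $u^{p-1}g$. The next lemma takes the place of slow volume growth.

\begin{lem} \label{lem2}
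For each $\eta>0$ there is a domain $\Omega_0\supset K'$ with
$\int_{\partial\Omega_0}w<\eta$.
\end{lem}
{\it Proof}:
Fix a smooth function $\theta:\R\rightarrow[0,1]$ that vanishes on $(-\infty,1]$,
equals one on $[2,\infty)$ and has $|\theta'|\le 2$. Let $s>0$ be so small that
$u>2s$ on $K'\cap U$. Since $M$ is complete, for any $\sigma>0$ there is a smooth
compactly supported $\psi:M\rightarrow[0,1]$ with $\psi=1$ on $K'$ and
$|\nabla\psi|\le\sigma$. Put $f=\psi\cdot\theta(u/s)$, extended by one over $K$.
Then $f$ is smooth, has compact support and equals one on $K'$. From (\ref{flux})
and the Cauchy-Schwarz inequality,
\begin{eqnarray}
\int_M w\,|\nabla f| & \le &
\frac{2}{s}\,(2s)^{9/4}\int_{\{s<u<2s\}}|\nabla u| \: + \: \sigma\,\vol\{u>s\} \\
& \le & \frac{2}{s}\,(2s)^{9/4}\,(2Fs)^{1/2}\,(Fs^{-p})^{1/2}
\: + \: \sigma F s^{-p} \nonumber \\
& \le & 16\,F\,s^{\frac74-\frac p2} \: + \: \sigma F s^{-p}. \nonumber
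\end{eqnarray}
As $\frac74-\frac p2\ge\frac18$, we can make the right-hand side less than $\eta$
by choosing first $s$ and then $\sigma$. By the coarea formula and Sard's theorem,
$f$ has a regular value $c\in(0,1)$ with $\int_{\{f=c\}}w<\eta$. Take
$\Omega_0=\{f\ge c\}$. \qed \\

We now replace $\partial\Omega_0$ by a stable hypersurface. Given a function $h$,
and a bounded set $\Omega$ of finite perimeter with reduced boundary
$\partial^*\Omega$, put
\begin{equation}
{\cal A}(\Omega) \: = \: \int_{\partial^*\Omega}w \: + \: \int_\Omega hw .
\end{equation}

\begin{lem} \label{lem3}
For all sufficiently small $\eta>0$, there are a domain $\Omega$ with
$K\subset\Int(\Omega)$, and a smooth function $h\ge 0$ on a neighborhood of
$\Omega$, such that\\
1. $\int_{\partial\Omega}w<\eta$.\\
2. $|\nabla h|\le\frac13h^2+u^{p-1}$ on $\partial\Omega$.\\
3. $\Omega$ is a stable critical point of ${\cal A}$.
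\end{lem}
{\it Proof}:
Take $\Omega_0$ from Lemma \ref{lem2}. By completeness, there is a smooth proper
function $\rho$ on $M$ that is bounded below, has $|\nabla\rho|\le 1$ and is
negative on $\Omega_0$. Let $\tau>0$ be the minimum of $u^{p-1}$ on
$\{0\le\rho\le 2\}$. Choose a smooth function $\beta:\R\rightarrow[0,\tau]$,
supported in $(0,1)$ and not identically zero. Let $y$ be the solution of
\begin{equation}
y' \: = \: \tfrac13\,y^2+\beta, \qquad y=0 \mbox{ on } (-\infty,0].
\end{equation}
It is nondecreasing and tends to $+\infty$ at some finite $s_*>0$. Subtracting a
constant in $(0,1)$ from $\rho$, we can assume that $s_*$ is a regular value of
$\rho$. We still have $u^{p-1}\ge\tau$ on $\{0\le\rho\le 1\}$. Put $h=y\circ\rho$
on $\{\rho<s_*\}$. Then $h$ vanishes on $\Omega_0$, and the inequality in part 2
holds on all of $U\cap\{\rho<s_*\}$.

The vector field $Z=\nabla\rho/|\nabla\rho|$ is smooth near the compact set
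$\{\rho=s_*\}$, while $h$ tends to infinity there. Hence there is an
$s_1\in(0,s_*)$ such that $Z$ is defined on $\{s_1\le\rho<s_*\}$ and satisfies
${\rm div}(wZ)+hw>0$ on this set. Fix $s_2\in(s_1,s_*)$. By compactness and lower
semicontinuity, ${\cal A}$ has a minimizer $\Omega$ among the sets of finite
perimeter with $K\subset\Omega\subset\{\rho\le s_2\}$. Since $h\ge 0$,
\begin{equation} \label{small}
\int_{\partial^*\Omega}w \: \le \: {\cal A}(\Omega) \: \le \: {\cal A}(\Omega_0)
\: = \: \int_{\partial\Omega_0}w \: < \: \eta .
\end{equation}

We claim that the boundary of $\Omega$ stays away from both obstacles. All
inclusions below are up to sets of measure zero. For almost every
$s\in(s_1,s_2)$, the divergence theorem gives
\begin{equation}
{\cal A}(\Omega)-{\cal A}(\Omega\cap\{\rho\le s\}) \: \ge \:
\int_{\Omega\cap\{\rho>s\}}\left({\rm div}(wZ)+hw\right).
\end{equation}
The left-hand side is nonpositive, so $\Omega\subset\{\rho\le s_1\}$.

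For the inner obstacle, let $C$ denote constants that depend only on $K$ and on
the restrictions of $g$ and $w$ to $K'$. In particular, they do not depend on
$\eta$. Choose $r_0\in(0,1)$ so that for each $x\in\partial K$, the exponential
map is a $2$-biLipschitz diffeomorphism from a Euclidean ball onto $B_{r_0}(x)$.
Fix such an $x$ and put $v(r)=\vol(B_r(x)-\Omega)$. The volume of
$B_{r_0}(x)\cap K$ has a positive lower bound. So for small $\eta$, the relative
isoperimetric inequality and (\ref{small}) imply that
\begin{equation} \label{vsmall}
v(r_0)^{m/n} \: \le \: C\eta .
\end{equation}
Now compare $\Omega$ with $\Omega\cup B_r(x)$. As $h=0$ on $K'$, the perimeter of
$\Omega$ in $B_r(x)$ is at most $Cv'(r)$ for almost every $r<r_0$. The
isoperimetric inequality for $B_r(x)-\Omega$ then gives $v^{m/n}\le Cv'$. If
$v(r_0/2)$ were positive, integration would give $v(r_0)^{1/n}\ge r_0/(2nC)$,
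which contradicts (\ref{vsmall}) when $\eta$ is small. Thus $\Omega$ contains the
$r_0/2$-neighborhood of $K$. This proves the claim.

Near its boundary, $\Omega$ is now an unconstrained local minimizer of a
prescribed mean curvature functional for the smooth metric $w^{2/m}g$. The
boundary of such a minimizer is a smooth embedded hypersurface when $n\le 7$; see
\cite[Theorem 2.2]{ZZ}. The lemma follows. \qed

\begin{lem} \label{lem4}
Let $\Omega$ be as in Lemma \ref{lem3}, and let $\Sigma$ be a component of
$\partial\Omega$, with the metric induced from $g$. Then for all
$\zeta\in C^\infty(\Sigma)$,
\begin{equation} \label{spectral}
\int_\Sigma\left(\frac{32}{7}\,|\nabla\zeta|^2+R_\Sigma\,\zeta^2\right)
\: \ge \: -\,\frac{13}{2}\int_\Sigma w^{2/m}\,\zeta^2 .
\end{equation}
\end{lem}
{\it Proof}:
Let $\nu$ be the outward unit normal, $A$ the second fundamental form and
$H={\rm div}_\Sigma\,\nu$ the mean curvature. Put $\phi=\log w$. Along $\Sigma$,
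write $\nabla\phi=Y+b\nu$ with $Y$ tangential. The equation for $u$ becomes
\begin{equation} \label{laplace}
\Delta\phi \: = \: \tfrac94\,u^{p-1}-\tfrac49\left(|Y|^2+b^2\right).
\end{equation}
The first variation of ${\cal A}$ with normal speed $\xi$ is
$\int_\Sigma(H+b+h)\,\xi w$. Hence
\begin{equation} \label{first}
H+b \: = \: -h .
\end{equation}
Under this variation, the derivative of $H$ is
$-\Delta_\Sigma\xi-(|A|^2+{\rm Ric}(\nu,\nu))\xi$ and the derivative of $b$ is
${\rm Hess}(\phi)(\nu,\nu)\,\xi-\langle Y,\nabla\xi\rangle$. After an integration
by parts, stability says that
\begin{equation} \label{second}
0 \: \le \: \int_\Sigma\Big(|\nabla\xi|^2+\big({\rm Hess}(\phi)(\nu,\nu)
+\partial_\nu h-|A|^2-{\rm Ric}(\nu,\nu)\big)\xi^2\Big)\,w .
\end{equation}
We have
\begin{eqnarray}
{\rm Hess}(\phi)(\nu,\nu) & = & \Delta\phi-\Delta_\Sigma\phi-Hb, \\
|A|^2+{\rm Ric}(\nu,\nu) & = & \tfrac12\left(R-R_\Sigma+|A|^2+H^2\right),
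\nonumber
\end{eqnarray}
the second line being the Gauss equation. Substitute these and (\ref{laplace})
into (\ref{second}), take $\xi=w^{-1/2}\zeta$, and integrate the term containing
$\Delta_\Sigma\phi$ by parts. The result is
\begin{eqnarray} \label{third}
0 & \le & \int_\Sigma\left(|\nabla\zeta|^2+\zeta\,\langle\nabla\zeta,Y\rangle
-\tfrac{7}{36}\,\zeta^2|Y|^2\right) \\
& & + \: \int_\Sigma\left(\tfrac12R_\Sigma-\tfrac12R+\tfrac94u^{p-1}
+\partial_\nu h-Q\right)\zeta^2, \nonumber
\end{eqnarray}
where $Q=\frac12(|A|^2+H^2)+Hb+\frac49b^2$.

Completing the square shows that the first integrand in (\ref{third}) is at most
$\frac{16}{7}|\nabla\zeta|^2$. Since $m\le 6$, we have $|A|^2\ge H^2/6$. Using
(\ref{first}), we obtain
\begin{equation}
Q \: \ge \: \tfrac{7}{12}H^2+Hb+\tfrac49b^2 \: = \:
\tfrac13(H+b)^2+\left(\tfrac12H+\tfrac13b\right)^2 \: \ge \: \tfrac13h^2 .
\end{equation}
So $\partial_\nu h-Q\le u^{p-1}$, by part 2 of Lemma \ref{lem3}. Also $R\ge 0$ on
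$\Sigma$. Thus the second integrand is at most
$\left(\frac12R_\Sigma+\frac{13}{4}u^{p-1}\right)\zeta^2$. Multiplying by two and
using (\ref{scale}) gives (\ref{spectral}). \qed \\ \\
{\bf Proof of Proposition \ref{prop1}}:\\
Let $\Omega$ and $\Sigma$ be as in Lemma \ref{lem4}. We claim that
\begin{equation} \label{component}
\Vs(\Sigma) \: \le \: \left(\frac{13}{2}\right)^{m/2}\int_\Sigma w .
\end{equation}
If $m=2$, take $\zeta=1$ in (\ref{spectral}). This gives
$-4\pi\chi(\Sigma)\le\frac{13}{2}\int_\Sigma w$, and the claim follows from
(\ref{surface}).

If $3\le m\le 6$, consider the Yamabe constant
\begin{equation}
{\cal Y} \: = \: \inf_{\zeta\ne 0}\:
\frac{\int_\Sigma\left(\frac{4(m-1)}{m-2}|\nabla\zeta|^2+R_\Sigma\zeta^2\right)}
{\left(\int_\Sigma|\zeta|^{2m/(m-2)}\right)^{(m-2)/m}} .
\end{equation}
We have $\frac{4(m-1)}{m-2}\ge 5>\frac{32}{7}$. Hence (\ref{spectral}) and
H\"older's inequality give
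\begin{equation} \label{yamabe}
{\cal Y} \: \ge \: -\,\frac{13}{2}\left(\int_\Sigma w\right)^{2/m}.
\end{equation}
If ${\cal Y}\ge 0$ then the first eigenfunction of the conformal Laplacian
provides a metric of nonnegative scalar curvature on $\Sigma$. Shrinking this
metric shows that $\Vs(\Sigma)=0$. If ${\cal Y}<0$ then there is a conformal
metric of unit volume with constant scalar curvature ${\cal Y}$ \cite{Trudinger}.
A multiple of it has scalar curvature $-1$ and volume $|{\cal Y}|^{m/2}$. Together
with (\ref{yamabe}), this proves (\ref{component}).

Summing over the components of $\partial\Omega$ gives
$\Vs(\partial\Omega)<(13/2)^{m/2}\eta$, which is less than $\delta$ for small
$\eta$. Finally, replace $\Omega$ by its component containing $K$. This can only
remove boundary components. \qed

\section{Proof of Proposition \ref{prop2}}

Regard $[0,\infty)\times X$ as a closed subset of $M$. Given $\delta>0$, apply
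Proposition \ref{prop1} with $K=\{0\}\times X$. Let $S$ be the union of the
components of $\partial\Omega$ that lie in $(0,\infty)\times X$. Then
$\Omega\cap([0,\infty)\times X)$ is a compact oriented cobordism between
$\{0\}\times X$ and $S$. Hence the projection to $X$ sends the fundamental class
of $S$ to that of $X$. A continuous map does not increase the simplicial norm of a
homology class. By (\ref{gromov}),
\begin{equation}
\|X\| \: \le \: \|S\| \: \le \: C_m\Vs(S) \: \le \: C_m\delta .
\end{equation}
As $\delta$ was arbitrary, $\|X\|=0$. The formulation in terms of bounded classes
is equivalent to this by duality \cite{Gromov82}. \qed

\section{Proof of Proposition \ref{prop3}}

We use two known results. The first is that a complete manifold with $R\ge 0$
either is Ricci-flat or has a complete metric with $R>0$ \cite{Kazdan}. For the
second, say that a contractible open $3$-manifold has {\em genus one} if it is an
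increasing union of solid tori, each of which lies in the interior of the next, is
null-homotopic in it and is not contained in a ball. Wang proved that such a
manifold has no complete metric of positive scalar curvature \cite{Wang}.

Let $M$ be as in the proposition, and suppose that it is not diffeomorphic to
$\R^3$. Then $M$ is not flat, so it is not Ricci-flat, and we can assume that
$R>0$. An increasing union of open $3$-balls is homeomorphic to $\R^3$
\cite{Brown}, and therefore diffeomorphic to it. Hence there is a compact set
$K\subset M$ that is not contained in any smooth ball. By the Poincar\'e
conjecture, every embedded $2$-sphere in $M$ bounds a ball.

By Proposition \ref{prop1} and (\ref{surface}), there is an exhaustion of $M$ by
connected domains $\Omega_j\supset K$ whose boundary components are spheres and
tori. Add to each $\Omega_j$ the bounded components of its complement. Since $M$
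has one end, $M-\Omega_j$ is now connected. Every closed connected surface in $M$
separates, so $\partial\Omega_j$ is also connected. It is not a sphere, by the
choice of $K$. Thus it is a torus.

As $M$ is simply-connected, the loop theorem provides a compressing disk for
$\partial\Omega_j$. Suppose that the disk lies outside $\Omega_j$. Adding a
neighborhood of it to $\Omega_j$ gives a domain bounded by a sphere. This domain
is a ball containing $K$, which is impossible. So the disk lies in $\Omega_j$.
Cutting along it gives a ball, which shows that $\Omega_j$ is a solid torus.

Since $M$ is contractible, we can pass to a subsequence so that each $\Omega_j$ is
contained and null-homotopic in $\Int(\Omega_{j+1})$. None of the $\Omega_j$ lies
in a ball. Thus $M$ has genus one, which contradicts Wang's theorem. \qed

\section{Proof of Corollary \ref{cor1}}
\noindent
1. A surface of genus at least two has positive simplicial volume. So the
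condition on $\partial N$ is necessary, by Proposition \ref{prop2}. If it holds,
give each end the metric of Example 1 and extend arbitrarily over the remaining
compact set.\\
2. Spherical space forms, $S^1\times S^2$, $\R^3$ and $S^1\times\R^2$ all have
complete metrics of positive scalar curvature. The connected sum construction of
\cite{GL80} is local, so their finite connected sums have such metrics as well.

Conversely, suppose that $\Int(N)$ has a complete metric of positive scalar
curvature. By a theorem of Schoen and Yau \cite{SY}, no subgroup of $\pi_1(N)$ is
isomorphic to the fundamental group of a closed surface of positive genus. Let $P$
be a prime summand of $N$ other than $D^3$ and $S^1\times S^2$. Then $P$ is
irreducible and $\pi_1(P)$ injects into $\pi_1(N)$. By part 1, all components of
$\partial P$ are tori. As $\pi_1(P)$ does not contain $\mathbb{Z}^2$, any such
torus is compressible, in which case $P=S^1\times D^2$. If $P$ is closed then by
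geometrization, it is spherical, or it is hyperbolic, or $\pi_1(P)$ contains
$\mathbb{Z}^2$. The last case has been excluded. So is the hyperbolic case,
because $\pi_1(P)$ would then contain a surface group \cite{KM}.\\
3. By Proposition \ref{prop2}, each component of $\partial N$ has zero simplicial
volume. By geometrization and \cite{Soma}, a closed $3$-manifold with this
property is a connected sum of graph manifolds. \qed

\end{document}
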